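\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyps}[theorem]{Hypotheses}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Square functions for convex curves]
{Square functions for convex curves:\\ A uniform estimate at the\\ restriction exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the reverse square function estimate in the optimal range
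$2\le p\le (d^2+d+2)/2$ for every convex curve in $\R^d$, and for the cone
over it. No smoothness or nondegeneracy is assumed, and the constants do not
depend on the curve. For polynomial curves divided into arcs of equal affine
arclength the estimate is uniform in the coefficients. The proof is an
induction on the dimension, in which sums of fractional powers are controlled
by a weighted decoupling inequality.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Consider a curve $\gamma:J_0\to\R^d$, $d\ge2$, defined on a compact interval,
and put
$$Q=\frac{d^2+d+2}{2}.$$
For the moment curve $(t,\dots,t^d)$ this is the critical exponent of Fourier
restriction theory. The adjoint restriction operator is bounded on $L^p$ for
$p>Q$ (Drury \cite{D}) and for no other $p$ (Arkhipov, Chubarikov and
Karatsuba \cite{ACK}). Bak, Oberlin and Seeger \cite{BOS1} obtained a weak
type bound at $p=Q$ when $d\ge3$. They showed in \cite{BOS} that, with the
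affine arclength measure
$$d\lambda=|\det(\gamma',\dots,\gamma^{(d)})|^{\frac{2}{d^2+d}}\,dt,$$
this bound is uniform over all monomial curves, and over simple polynomial
curves of a given degree. Away from the endpoint, Stovall \cite{St} proved
uniform bounds for all polynomial curves of a given degree. The model for
these results is Sj\"olin's theorem \cite{Sj} for convex curves in the plane.

We study the same question of uniformity for the reverse square function
inequality at the exponent $Q$. In the plane this is the $L^4$ inequality of
Fefferman \cite{F} and C\'ordoba \cite{Co}. It underlies both restriction and
Bochner--Riesz estimates, and its proof uses only convexity. For $d\ge3$ the
corresponding orthogonality argument stops at $p=2d<Q$, see \cite{GGPRY}.
After Guth, Wang and Zhang \cite{GWZ} had treated the light cone in $\R^3$,
the exponent $Q$ was reached for the moment curve by Maldague \cite{M} when
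$d=3$, and by Guth and Maldague \cite{GM} in general. Refinements are in
\cite{GMO}, \cite{JO}. These arguments rely on the self-similarity of the
moment curve. The sharp results for degenerate curves that we know of, such as
those in \cite{BIS}, concern plane curves.

Here we show that convexity suffices in every dimension.

\begin{definition}
(i) A continuous curve $\gamma:J_0\to\R^d$ is {\rm convex} if no affine
hyperplane contains $\gamma(t)$ for more than $d$ values of $t$.

(ii) For an interval $J\subset J_0$ let
$$P_J=P^\gamma_J=\conv\{\gamma(t)-\gamma(t'):t,t'\in J\}.$$
For $0<\delta\le1$, a {\rm $\delta$-family} for $\gamma$ is a finite
collection $\Theta$ of nonoverlapping intervals $\theta\subset J_0$ whose
volumes satisfy $|P_\theta|\ge\delta|P_{J_0}|$.

(iii) Given $A\ge1$, set
$$\Omega_\theta=\gamma(\theta)+AP_\theta\subset\R^d,\qquad
\Omega^*_\theta=\{\rho(1,z):1\le\rho\le2,\ z\in\Omega_\theta\}\subset\R^{1+d}.$$
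\end{definition}

The curves $(t^{a_1},\dots,t^{a_d})$, $t>0$, with distinct nonzero real
exponents are convex. So is $(t,\dots,t^{d-1},\phi(t))$ whenever
$\phi^{(d-1)}$ is continuous and strictly increasing. Thus the torsion of a
convex curve may vanish to infinite order, or almost everywhere. We write
$\spec f$ for the support of $\widehat f$.

\begin{theorem}\label{curvethm}
Let $d\ge2$, $2\le p\le Q$, $A\ge1$ and $\eps>0$. For every convex curve in
$\R^d$, every $\delta$-family $\Theta$ and all Schwartz functions $f_\theta$
with $\spec f_\theta\subset\Omega_\theta$,
\begin{equation}\label{SQ}
\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_p\le
C(d,p,A,\eps)\,\delta^{-\eps}\,
\Big\|\Big(\sum_{\theta\in\Theta}|f_\theta|^2\Big)^{1/2}\Big\|_p.
\end{equation}
\end{theorem}

\begin{theorem}\label{conethm}
Under the same assumptions, \eqref{SQ} holds for Schwartz functions on
$\R^{1+d}$ with $\spec f_\theta\subset\Omega^*_\theta$.
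\end{theorem}

For the moment curve and intervals of equal length, Theorem \ref{curvethm} is
the theorem of \cite{M}, \cite{GM}, and already there the range of $p$ cannot
be enlarged. For the circle, Theorem \ref{conethm} is the square function
estimate of \cite{GWZ}. None of these results is used in our proof.

For polynomial curves the natural arcs are those of equal affine arclength.

\begin{theorem}\label{polthm}
Let $\gamma$ be a polynomial curve in $\R^d$, of degree at most $k$, which is
not contained in a hyperplane. Let $\Theta$ be the division of any compact
interval into $N$ intervals of equal affine arclength. Then, for $2\le p\le Q$,
the conclusions of Theorems \ref{curvethm} and \ref{conethm} hold with the
constant $C(d,k,p,A,\eps)N^\eps$.
\end{theorem}

All three theorems have an $\eps$-loss, so they do not contain the Lorentz
space estimates of \cite{BOS}. We also leave open whether $\delta^{-\eps}$ in
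\eqref{SQ} can always be replaced by $(\#\Theta)^\eps$.

\subsection*{The method}
Group the $f_\theta$ into sums $f_I$ over short arcs $I$. A local
Hausdorff--Young inequality bounds the transversal part of
$\|\sum f_\theta\|_Q^Q$ by
$$\int\Big(\sum_I|f_I|^s\Big)^{Q-d},\qquad s=\frac{Q}{Q-d}\le2,$$
and $Q-d$ is exactly the critical exponent in dimension $d-1$. Since $s\le2$,
averages of $|f_I|^s$ are controlled by averages of $|f_I|^2$, and in the end
by the square function. What is removed by averaging has its frequencies near
the tangent directions of $\gamma$. These form a cone over a convex curve in
$\R^{d-1}$, which makes an induction on $d$ possible. The induction also has
to carry the decoupling inequality
\begin{equation}\label{DEC}
\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_p\le C(d,A,\eps)\,\delta^{-\eps}
\Big(\sum_{\theta\in\Theta}\|f_\theta\|_p^2\Big)^{1/2},\qquad p=d(d+1).
\end{equation}
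We denote by $\cD(d)$ the statement that \eqref{DEC} holds for all convex
curves in $\R^d$ when $\spec f_\theta\subset\Omega_\theta$. It is proved along
the way. For the moment curve it is the theorem of Bourgain, Demeter and Guth
\cite{BDG}; for convex plane curves see Roy \cite{R}.

Several ideas are borrowed. The splitting into high and low frequencies comes
from \cite{GMW}, and it is combined with cone estimates in \cite{M},
\cite{GM}, \cite{GGW}. Our recursion, in which the finest square function is
set aside as an error term, is modelled on that of Cushman, Demeter and Wu
\cite{CDW}; see also \cite{CDW2}. The truncation of the cone is from
\cite{GWZ}, and the reduction to a transversal estimate is from \cite{BG}.
Proposition \ref{weighted} joins the iteration of Pramanik and Seeger
\cite{PS} to a form of refined decoupling \cite{GIOW}; for another weighted
form see \cite{CLPY}.

\subsubsection*{This paper.}
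The geometric facts are collected in \S\ref{geom}. In \S\ref{weightsect} we
derive a weighted inequality from $\cD(d-1)$, and in \S\ref{powers} we use it
to estimate $\sum|f_I|^s$. Theorems \ref{curvethm} and \ref{conethm} are
proved in \S\ref{mainproof}, and Theorem \ref{polthm} in \S\ref{polsect}.

Intervals are compact and nondegenerate, and $B$ is the unit ball. The letters
$C,c$ stand for positive constants depending only on the dimensions and on
$A$. The constants implicit in $\lc$ and $\approx$ may also depend on $p$ and
on parameters called $\eps$, $\eta$, $L$. They never depend on the curve or on
$\delta$. A $\delta$-family is also a $\delta'$-family for $\delta'<\delta$,
so we always assume that $\delta$ is small in terms of these parameters.

\section{Convex curves}\label{geom}

For a convex curve in $\R^n$, each $P_J$ is a symmetric convex body. By John's
theorem a linear change of coordinates gives $B\subset P_J\subset\sqrt n B$.
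We then call $J$ {\it normalized}.

\begin{lemma}\label{basic}
Let $\gamma:J\to\R^n$ be convex and $0<\sigma<1$.

(a) If $I\subset J$ and $|P_I|\ge\sigma|P_J|$, then $c\sigma P_J\subset P_I$.

(b) In any collection of nonoverlapping intervals $I\subset J$, all but
$C/\sigma$ satisfy $P_I\subset\sigma P_J$. A $\sigma$-family has at most
$C/\sigma$ members.

(c) $J$ is a union of consecutive intervals $J_1,\dots,J_m$, $m\le C/\sigma$,
such that $|P_{J_j}|=\sigma|P_J|$ for $j<m$ and $|P_{J_m}|\le\sigma|P_J|$.
\end{lemma}

We call $J_1,\dots,J_m$ a {\it $\sigma$-subdivision} of $J$.

\begin{proof}
Normalize $J$. If $P_I$ has inradius $\rho$, then it lies in a slab of width
$2\rho$, so $|P_I|\le C\rho$. This gives (a). Each coordinate $\gamma_i$ takes
each value at most $n$ times. Hence $\sum_I|\gamma_i(I)|\le C$, and therefore
$\sum_I\operatorname{diam}P_I\le C$. This gives the first part of (b). The
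second part follows because $|P_I|\ge\sigma|P_J|$ excludes
$P_I\subset\frac\sigma2P_J$. For (c), choose the intervals from left to right,
using the continuity of $|P_{[a,b]}|$ in $b$, and apply (b).
\end{proof}

We say that a $C^1$ curve in $\R^d$ has {\it independent tangents} if
$\inn{x}{\gamma'}$ has at most $d-1$ zeros for every $x\ne0$. Such a curve is
convex, by Rolle's theorem. To reduce to these curves we use three classical
facts (see \cite{P} and \cite[Parts V and VII]{PSz}), in which $W$ denotes the
Wronskian.

\begin{enumerate}
\item[(F1)] If $u\not\equiv0$ is continuous on an interval and changes sign at
most $d$ times, then $t\mapsto\int e^{ty}u(y)\,dy$ has at most $d$ real zeros,
counted with multiplicity.
\item[(F2)] If $W(v_1),W(v_1,v_2),\dots,W(v_1,\dots,v_k)$ have no zeros on an
interval, then every nontrivial linear combination of $v_1,\dots,v_k$ has at
most $k-1$ zeros there.
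\item[(F3)] With $\Lambda v=W(v_1,\dots,v_k,v)$,
$$W(\Lambda v_{k+1},\dots,\Lambda v_{k+j})
=W(v_1,\dots,v_k)^{j-1}\,W(v_1,\dots,v_{k+j}).$$
\end{enumerate}

\begin{lemma}\label{reduction}
In proving \eqref{SQ} or \eqref{DEC}, for curves or for cones, one may assume
that $\gamma$ has independent tangents.
\end{lemma}

\begin{proof}
For $h>0$ let
$$\gamma^h(t)=\int_{J_0}e^{-(t-y)^2/h}\gamma(y)\,dy\Big/
\int_{J_0}e^{-(t-y)^2/h}\,dy .$$
Then $\gamma^h\to\gamma$ uniformly on $J_0$ as $h\to0$. Each $P_\theta$ is a
neighborhood of the origin, so for small $h$ we may replace
$(\gamma,A,\delta)$ by $(\gamma^h,2A,\delta/2)$. By (F1) we may therefore
assume that $\gamma$ is analytic on $\R$, and that every nontrivial
combination of $1,\gamma_1,\dots,\gamma_d$ has at most $d$ real zeros, counted
with multiplicity.

Fix $t_0\notin J_0$. Such a combination is determined by its Taylor polynomial
of degree $d$ at $t_0$. Hence there is a basis $v_1,\dots,v_{d+1}$ of these
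combinations in which $v_k$ has Taylor polynomial $(t-t_0)^{d+1-k}$. In
particular $v_{d+1}=1$. If $W(v_1,\dots,v_k)$ vanished at $t\in J_0$, then a
nontrivial combination of $v_1,\dots,v_k$ would have $k$ zeros at $t$ and
$d+1-k$ zeros at $t_0$. So these Wronskians do not vanish on $J_0$. By (F3)
and (F2), the function
$$W(v_1',\dots,v_k')=\pm W(v_1,\dots,v_k,v_{d+1}),\qquad 1\le k\le d,$$
has at most $d-k$ zeros in $J_0$. On an interval free of all these zeros
$\gamma$ has independent tangents, by (F2). Apart from at most $d^2$ members,
$\Theta$ splits into at most $d^2$ families, each lying in such an interval.
The triangle inequality finishes the proof.
\end{proof}

\begin{lemma}\label{transv}
Let $\gamma:J\to\R^d$ have independent tangents, let $J$ be normalized, and
let $J_1,\dots,J_m$ be a $\nu$-subdivision. Let $\cG$ consist of $d-1$ of the
intervals $J_1,\dots,J_{m-1}$. Then there is a unit vector $x$ such that
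$\inn x{\gamma'}$ changes sign exactly once in each $G\in\cG$, and
$$|\inn{x}{\gamma'(t)}|\ge c\nu|\gamma'(t)|>0$$
whenever $t$ is not interior to a member of $\cG$.
\end{lemma}

\begin{proof}
Let $G\in\cG$. By Lemma \ref{basic}(a), the convex set
$\conv\gamma(G)-\gamma(\min G)$ has width at least $c\nu$ in every direction.
So it contains a ball of radius $c\nu$, with center $z_G$, $|z_G|\le C$. Choose
a unit vector $x$ orthogonal to the $d-1$ vectors $z_G$.

If $|y-x|\le c'\nu$ with $c'$ small, then $\inn y\cdot$ takes both signs on
each of these balls. Hence $\inn y{\gamma'}$ takes both signs on each $G$.
Since it has at most $d-1$ zeros, it has exactly one in the interior of each
$G$, and no others. Thus, for $t$ as in the statement,
$\inn y{\gamma'(t)}\ne0$ for all such $y$. This is the asserted inequality.
\end{proof}

\section{A weighted decoupling inequality}\label{weightsect}

For a symmetric convex body $R\subset\R^D$ put
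$\|x\|_R=\sup_{\xi\in R}\inn x\xi$. A function $g>0$ is {\it $R$-tempered of
order $M$} if
$$g(x+y)\le(1+\|y\|_R)^M g(x),\qquad x,y\in\R^D.$$
When no order is mentioned we mean $M=D+3$. A sum of $R_j$-tempered functions
is tempered for $\conv\bigcup_jR_j$.

Let $w_R$ be the multiple of $(1+\|x\|_R)^{-D-1}$ with integral one. Then
$w_R$ is $R$-tempered of order $D+1$, and so is $u*w_R$ for every nonzero
integrable $u\ge0$. Moreover
\begin{align}
w_R*w_{\mu R}&\lc w_{\mu R},\qquad 0<\mu\le1,\label{ww}\\
|u|&\lc|u|*w_R,\qquad u\in L^\infty,\ \spec u\subset CR.\label{locconst}
\end{align}
John's theorem reduces these inequalities to the standard case of a ball. In
the same way, a linear change of variables in one fixed Schwartz function
gives $\varphi_R\ge0$ with integral one and $\spec\varphi_R\subset R$, such
that $g*\varphi_R\approx g$ for all $R$-tempered $g$.

Let $n\ge1$ and $q=n(n+1)$. For $g>0$ we write
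$$[h,g]=\int_{\R^D}|h|^q g^{1-q/2}\,dx.$$
This is nonincreasing in $g$, and hence
\begin{equation}\label{trivial}
\Big[\sum_{j=1}^kh_j,\sum_{j=1}^kg_j\Big]\le k^{q-1}\sum_{j=1}^k[h_j,g_j].
\end{equation}

\begin{proposition}\label{weighted}
Assume $\cD(n)$. Let $0<\sigma\le1/2$ and $L\in\mathbb N$. Let
$\Gamma:J\to\R^n$ be convex and let $\cI$ be a $\sigma^L$-family for $\Gamma$.
For $I\in\cI$ let $h_I$ be a bounded function on $\R^D$ with compact spectrum,
and let $g_I$ be $R_I$-tempered. Suppose that for every interval $H\subset J$
there are a linear map $\pi_H:\R^D\to\R^n$ and a point $z_H\in\R^n$ such that
\begin{equation}\label{cyl}
z_H+\pi_H(\spec h_I)\subset\Gamma(I)+\sigma P^\Gamma_H,\qquad
\pi_H(R_I)\subset\sigma^{-2}P^\Gamma_H
\end{equation}
for all but at most $\sigma^{-7}$ of the $I\in\cI$ contained in $H$. Then
$$\Big[\sum_Ih_I,\sum_Ig_I\Big]\lc\sigma^{-C}\sum_I[h_I,g_I].$$
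\end{proposition}

\begin{proof}
The function $\sup_yg_I(x+y)(1+\sigma^3\|y\|_{R_I})^{-M}$ lies between $g_I(x)$
and $\sigma^{-3M}g_I(x)$, and it is $\sigma^3R_I$-tempered. So at the cost of a
factor $\sigma^{-C}$ we may assume that $g_I$ is $\sigma^3R_I$-tempered.

Let $\beta_k$ be the best constant in the desired inequality for subfamilies of
$\cI$ contained in an interval $H$ with $|P_H|\le\sigma^k|P_J|$. Then
$\beta_{L+1}=0$. It suffices to prove that for every $\eps>0$
\begin{equation}\label{betarec}
\beta_k\lc\sigma^{-\eps}\beta_{k+1}+\sigma^{-C},
\end{equation}
and to iterate this with $\eps=1/(L+1)$.

Fix such an $H$ and such a subfamily, and let $H_1,\dots,H_m$ be a
$\sigma$-subdivision of $H$. At most $C\sigma^{-7}$ of the $I$ violate
\eqref{cyl} or are not contained in any $H_j$. By \eqref{trivial} they account
for the last term in \eqref{betarec}. Let $h_j$ and $g_j$ be the sums of the
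$h_I$ and $g_I$ over the remaining $I\subset H_j$, omitting those $j$ for which
there are none. Put $h=\sum h_j$ and $g=\sum g_j$.

Let $\varphi=\varphi_{\sigma P_H}$, a function on $\R^n$, and let $\pi_H^t$ be
the transpose of $\pi_H$. For $x\in\R^D$ and a function $u$ on $\R^D$ set
$$u^x(y)=\varphi(y)\,u(x+\pi_H^ty),\qquad y\in\R^n.$$
Then $h_j^x$ is a Schwartz function. By \eqref{cyl} and Lemma \ref{basic}(a),
$$z_H+\spec h_j^x\subset\Gamma(H_j)+2\sigma P_H\subset\Gamma(H_j)+CP_{H_j},
\qquad j<m.$$
We apply $\cD(n)$ to the terms with $j<m$, the triangle inequality to the term
$j=m$, and then H\"older's inequality:
$$\|h^x\|_q^q\lc\sigma^{-\eps}\Big(\sum_j\|h_j^x\|_q^2\Big)^{q/2}
\le\sigma^{-\eps}g(x)^{q/2-1}\sum_jg_j(x)^{1-q/2}\|h_j^x\|_q^q.$$
Multiply by $g(x)^{1-q/2}$ and integrate in $x$. The second condition in
\eqref{cyl} gives $\|\pi_H^ty\|_{\sigma^3R_I}\le\|y\|_{\sigma P_H}$. Thus
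translation by $\pi_H^ty$ changes $g$ and $g_j$ by a factor of at most
$(1+\|y\|_{\sigma P_H})^{M}$, up or down. By the rapid decay of $\varphi$,
$$\int g(x)^{1-q/2}\|h^x\|_q^q\,dx\approx\|\varphi\|_q^q\,[h,g],$$
and likewise for each pair $h_j,g_j$. Therefore
$[h,g]\lc\sigma^{-\eps}\sum_j[h_j,g_j]$. Since
$|P_{H_j}|\le\sigma^{k+1}|P_J|$, this proves \eqref{betarec}.
\end{proof}

\section{Sums of fractional powers}\label{powers}

In this section $d\ge2$, and we assume $\cD(d-1)$. Put
$$n=d-1,\qquad q=d(d-1),\qquad r_0=1+q/2=Q-d.$$
We treat two cases at once:
\begin{itemize}
\item[(S)] $2\le p\le Q$ and $r=r_0$;
\item[(D)] $p=d(d+1)$ and $r=d^2$.
\end{itemize}
In both cases let $s=p/r$. Then
\begin{equation}\label{exps}
r\ge d,\qquad p\le r+d,\qquad s\le2.
\end{equation}

\begin{hyps}\label{hyp}
Let $J$ be an interval of length at most $C$. Let $\gamma:J\to\R^d$ be a $C^1$
curve with $\gamma_1(t)=t$, and write $\gamma'=(1,\Gamma)$. Let
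$\Pi:\R^d\to\R^n$ be linear and $\bar\gamma=\Pi\gamma$. Let $\ell$ and $\kappa$
be powers of $2$ with $\delta^2\le\ell\le\kappa\le1$.

(i) $\Gamma$ and $\bar\gamma$ are convex curves in $\R^n$.

(ii) $\cI$ consists of $K$ intervals, each the intersection of $J$ with a
dyadic interval of length $\kappa$. It is a $\delta^{3d}$-family both for
$\Gamma$ and for $\bar\gamma$.

(iii) $\Theta$ consists of nonoverlapping intervals with
$\ell/2<|\theta|\le\ell$, each contained in a member of $\cI$. The $f_\theta$
are Schwartz functions with $\spec f_\theta\subset\Omega_\theta^*$, and
$f_I=\sum_{\theta\subset I}f_\theta$.
\end{hyps}

\begin{proposition}\label{kakeya}
Under Hypotheses \ref{hyp}, for every $\eps>0$,
$$\Big\|\sum_{I\in\cI}|f_I|^s\Big\|_r^r\lc
\delta^{-\eps}K^{r-r_0}\sum_{I\in\cI}\|f_I\|_p^p
+K^r\Big\|\Big(\sum_{\theta\in\Theta}|f_\theta|^2\Big)^{1/2}\Big\|_p^p.$$
\end{proposition}

For the proof fix a small $\eta>0$. Let $\sigma$ be the power of $2$ with
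$\delta^\eta\le\sigma<2\delta^\eta$, and let $\tau=\sigma^3$. Then $\cI$ is a
$\sigma^L$-family for both curves, with $L\le C/\eta$.

For $I\in\cI$ choose $t_I\in I$, and write the points of $\R^{1+d}$ as
\begin{equation}\label{coords}
\xi=(\xi_0,\xi')=a\,(1,\gamma(t_I))+(0,\kappa\zeta),\qquad
a\in\R,\quad\zeta\in\R^d,\quad b=\zeta_1 .
\end{equation}
Thus $a=\inn{e_0}\xi$ and $b=\inn{e_I}\xi$, where
$e_I=\kappa^{-1}(e_1-t_Ie_0)$. Set
$$T_I=\conv\{\pm\gamma'(t):t\in I\},\qquad
R_I^\alpha=\{\xi:|a|\le\alpha,\ \zeta\in T_I\},\qquad R_I=R_I^1.$$
On $R_I$ we have $|a|,|b|\le1$. For $t,t'\in I$ and $\zeta\in T_I$ it is
immediate that
\begin{equation}\label{TI}
\gamma(t)-\gamma(t')\in|t-t'|\,T_I,\qquad
\zeta-\zeta_1\gamma'(t_I)\in\{0\}\times P_I^\Gamma.
\end{equation}

Let $\alpha$ be a power of $2$ with $\tau\kappa\le\alpha\le1$. A {\it cell of
type $\alpha$} is a rectangle
$$Z=\{(a,b):|a-a_*|\le\tau\alpha,\ |b-b_*|\le\tau\},$$
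where $|a_*|\le\alpha$, and where $|a_*|\ge\alpha/2$ unless
$\alpha=\tau\kappa$. The cell is {\it high} if it is not contained in
$[-\sigma,\sigma]^2$.

\begin{lemma}\label{cell}
Let $Z$ be a high cell of type $\alpha$. For $I\in\cI$ let $h_I$ be bounded,
with spectrum in $\{\xi:(a,b)\in Z,\ \zeta\in T_I\}$, and let $g_I$ be
$R_I^\alpha$-tempered. Then
$$\Big[\sum_Ih_I,\sum_Ig_I\Big]\lc\sigma^{-C}\sum_I[h_I,g_I].$$
\end{lemma}

\begin{proof}
Let $\Delta=\kappa\max\{1,\tau/\alpha\}$. Let $U$ run over the intersections of
$J$ with dyadic intervals of length $\Delta$ which contain a member of $\cI$.
Denote by $h_U$ and $g_U$ the sums of $h_I$ and $g_I$ over $I\subset U$. Then
$g_U$ is tempered for $R_U=\conv\bigcup_{I\subset U}R_I^\alpha$. We shall show
\begin{equ ation}\label{stages}
\Big[\sum_Uh_U,\sum_Ug_U\Big]\lc\sigma^{-C}\sum_U[h_U,g_U],\qquad
[h_U,g_U]\lc\sigma^{-C}\sum_{I\subset U}[h_I,g_I].
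\end{equation}

\subsubsection*{The first inequality.}
If $\alpha=\tau\kappa$, then $\Delta=1$. There are at most $C$ intervals $U$,
and \eqref{trivial} suffices. Otherwise we apply Proposition \ref{weighted} to
the curve $\bar\gamma$ and the intervals $U$. Given $H\subset J$, write
$P_H=P_H^{\bar\gamma}$, choose $t_H\in H$, and put
$$z_H=\bar\gamma(t_H),\qquad\pi_H\xi=a_*^{-1}\,\Pi(\xi'-\xi_0\gamma(t_H)).$$
For $I\subset U\subset H$, in the coordinates \eqref{coords},
$$\pi_H\xi=\frac a{a_*}\big(\bar\gamma(t_I)-\bar\gamma(t_H)\big)
+\frac\kappa{a_*}\Pi\zeta .$$
Suppose that
\begin{equation}\label{goodU}
\Delta\,\bar\gamma'(t)\in\tau^2P_H\qquad\text{for all }t\in U.
\end{equation}
Since $\kappa/|a_*|\le2\Delta/\tau$, the last term then lies in $2\tau P_H$
whenever $\zeta\in T_I$. Also $|a/a_*-1|\le2\tau$ on $Z$, and $|a/a_*|\le2$ on
$R_I^\alpha$. Hence
$$z_H+\pi_H(\spec h_U)\subset\bar\gamma(U)+4\tau P_H,\qquad
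\pi_H(R_U)\subset3P_H,$$
and \eqref{cyl} holds.

It remains to count the $U\subset H$ for which \eqref{goodU} fails. Normalize
$H$ for $\bar\gamma$. For such a $U$, some coordinate $u$ of $\bar\gamma$
satisfies $|u'|>\tau^2/(n\Delta)$ at a point of $U$. Now $u'$ is an affine
function of $\Gamma$, so it is constant or takes each value at most $n$ times.
Therefore, for all but $C$ of these $U$, the inequality holds throughout $U$
and $|U|=\Delta$. In that case $P_U^{\bar\gamma}\not\subset c\tau^2P_H$. By
Lemma \ref{basic}(b) there are at most $C\tau^{-2}\le\sigma^{-7}$ exceptions
in all.

\subsubsection*{The second inequality.}
If $\alpha\ge\tau$, then each $U$ is a member of $\cI$ and there is nothing to
prove. Let $\alpha<\tau$, so that $\alpha\Delta=\tau\kappa$. On $Z$ we have
$|a|\le2\alpha<\sigma$. As $Z$ is high, it follows that $|b_*|\ge\sigma/2$.

We apply Proposition \ref{weighted} to the curve $\Gamma$ on $U$. Given
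$H\subset U$, now write $P_H=P_H^\Gamma$ and choose $t_H\in H$. Let
$\varpi:\R^d\to\R^n$ be the linear map with
$\varpi(1,z)=z-\Gamma(t_H)$ for $z\in\R^n$, and put
$$z_H=\Gamma(t_H),\qquad
\pi_H\xi=(\kappa b_*)^{-1}\varpi(\xi'-\xi_0\gamma(t_H)).$$
For $I\subset H$ and $\zeta\in T_I$, \eqref{TI} gives $v\in P_I^\Gamma$ such
that
$$\pi_H\xi=\frac{a}{\kappa b_*}\int_{t_H}^{t_I}\big(\Gamma(t)-\Gamma(t_H)\big)dt
+\frac b{b_*}\big(\Gamma(t_I)-\Gamma(t_H)\big)+\frac v{b_*}.$$
If $|a|\le2\alpha$, the first term lies in $4\sigma^2P_H$. By Lemma
\ref{basic}(b), all but $C\sigma^{-3}$ of the $I\subset H$ satisfy
$P_I^\Gamma\subset\sigma^3P_H$, and for these the third term lies in
$2\sigma^2P_H$. Finally $|b/b_*-1|\le2\sigma^2$ on $Z$, and
$|b/b_*|\le2/\sigma$ on $R_I^\alpha$. For these $I$ we obtain
$$z_H+\pi_H(\spec h_I)\subset\Gamma(I)+8\sigma^2P_H,\qquad
\pi_H(R_I^\alpha)\subset3\sigma^{-1}P_H.$$
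This gives \eqref{cyl}, and \eqref{stages} is proved.
\end{proof}

Fix a probability density $\omega$ on $\R^2$ with spectrum in $[-1,1]^2$ and
$\omega(u)\approx(1+|u|)^{-d-5}$. For instance, one may take a multiple of
$(1+|u|)^{-d-5}*\varphi_B$. Define the averages
$$E_{I,\mu}g(x)=\int g\big(x-\mu^{-1}(u_1e_0+u_2e_I)\big)\,\omega(u)\,du .$$
The multiplier of $E_{I,\mu}$ is supported where $|a|,|b|\le\mu$.

\begin{lemma}\label{onescale}
Let $\sigma\le\mu\le1$, and let $g_I\in L^r\cap L^\infty$ be $R_I$-tempered of
order $d+2$. Then
$$\Big\|\sum_Ig_I\Big\|_r^r\lc\Big\|\sum_IE_{I,\mu}g_I\Big\|_r^r
+\sigma^{-C}K^{r-r_0}\sum_I\|g_I\|_r^r .$$
\end{lemma}

\begin{proof}
Let $G=\sum g_I$ and $\tilde g_I=g_I*\varphi_{R_I}$. Then
$\tilde g_I\approx g_I$ and $\spec\tilde g_I\subset R_I$. Fix
$\chi\in C_c^\infty(\R^2)$ equal to one on $[-1,1]^2$. Cover $[-1,1]^2$ by
$O(\tau^{-2}\log\delta^{-1})$ cells $Z$, with a smooth partition of unity
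$\{\psi_Z\}$ which satisfies
$|\partial_a^i\partial_b^j\psi_Z|\le C_{ij}(\tau\alpha)^{-i}\tau^{-j}$ on cells
of type $\alpha$. We decompose $\tilde g_I$ by means of the multipliers
$$\chi(a/\mu,b/\mu)\qquad\text{and}\qquad
\psi_Z(a,b)\big(1-\chi(a/\mu,b/\mu)\big).$$
The first piece is pointwise $\lc E_{I,\mu}g_I$. The other pieces, denoted by
$h_{I,Z}$, vanish unless $Z$ is high. There are $\lc\sigma^{-C}$ cells, so
\begin{equation}\label{hilo}
\|G\|_r\lc\Big\|\sum_IE_{I,\mu}g_I\Big\|_r
+\sigma^{-C}\max_Z\Big\|\sum_Ih_{I,Z}\Big\|_r .
\end{equation}

Fix a high cell $Z$ of type $\alpha$ and write $h_I=h_{I,Z}$. Then
$$h_I(x)=\int\tilde g_I(x-u_1e_0-u_2e_I)\,k(u)\,du,$$
where, since $\mu\ge\tau$,
$$|k(u)|\lc\tau^2\alpha\,(1+\tau\alpha|u_1|)^{-2}(1+\tau|u_2|)^{-d-4}.$$

Consider case (D), where $r\ge q$. The map $(g_I)\mapsto\sum h_I$ is linear,
and it makes sense for arbitrary functions $g_I$. By Lemma \ref{cell} with all
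weights equal to $1$, it maps $\ell^q(L^q)$ to $L^q$ with norm
$\lc\sigma^{-C}K^{1/2-1/q}=\sigma^{-C}K^{1-r_0/q}$. It maps
$\ell^\infty(L^\infty)$ to $L^\infty$ with norm $\lc K$. By the Riesz--Thorin
theorem it maps $\ell^r(L^r)$ to $L^r$ with norm $\lc\sigma^{-C}K^{1-r_0/r}$.
Together with \eqref{hilo} this proves the lemma in this case.

In case (S) we have $r=1+q/2\le q$. Put
$$g_I^\alpha(x)=\int_\R g_I(x-ue_0)\,\frac{\alpha\,du}{(1+\alpha|u|)^2}.$$
Since $\|e_I\|_{R_I}\le1$, the bound for $k$ gives
$|h_I|\lc\sigma^{-C}g_I^\alpha$. Moreover $g_I^\alpha$ is
$R_I^\alpha$-tempered of order $d+4$. To see this, write $y=ue_0+y'$ with $y'$
orthogonal to $(1,\gamma(t_I))$. Then
$\|y\|_{R_I^\alpha}=\alpha|u|+\|y'\|_{R_I}$, and the two translations change
$g_I^\alpha$ by factors of at most $(1+\alpha|u|)^2$ and
$(1+\|y'\|_{R_I})^{d+2}$. The average defining $g_I^\alpha$ is the same for all
$I$, so $\|\sum g_I^\alpha\|_r\le2\|G\|_r$. H\"older's inequality, with
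$q-r=q/2-1$, and Lemma \ref{cell} now yield
\begin{align*}
\Big\|\sum_Ih_I\Big\|_r^r
&\le\Big[\sum_Ih_I,\sum_Ig_I^\alpha\Big]^{r/q}
\Big(\int\Big(\sum_Ig_I^\alpha\Big)^r\Big)^{1-r/q}\\
&\lc\sigma^{-C}\Big(\sum_I\|g_I\|_r^r\Big)^{r/q}\big(\|G\|_r^r\big)^{1-r/q}.
\end{align*}
Insert this in \eqref{hilo}. As $\|G\|_r$ is finite, Young's inequality allows
us to absorb the last factor in the left hand side.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{kakeya}}]
We may discard the $I$ with $f_I=0$. We first locate the spectrum of $|f_I|^2$.
For $\theta,\theta'\subset I$, a point in the spectrum of
$f_\theta\overline{f_{\theta'}}$ has the form $\rho(1,z)-\rho'(1,z')$. Here
$\rho,\rho'\in[1,2]$ and, by \eqref{TI},
$$z\in\gamma(t)+A\ell T_I,\qquad z'\in\gamma(t')+A\ell T_I$$
for some $t\in\theta$, $t'\in\theta'$. In the coordinates \eqref{coords} we have
$a=\rho-\rho'$ and
$$\kappa\zeta=a(z-\gamma(t_I))+\rho'(z-z')
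\in\rho'\big(\gamma(t)-\gamma(t')\big)+C(|a|\kappa+\ell)\,T_I .$$
In particular $\spec|f_I|^2\subset CR_I$. The first coordinate reads
$\kappa b=\rho'(t-t')+O(|a|\kappa+\ell)$. So, for $\ell/\kappa\le\mu\le1$,
\begin{equation}\label{chords}
|a|,|b|\le\mu\quad\Longrightarrow\quad
|t-t'|\le C\mu\kappa\ \text{ and }\ \xi\in C\mu R_I .
\end{equation}
Write $w_{I,\mu}=w_{\mu R_I}$. This function is $\mu R_I$-tempered of order
$d+2$, so $E_{I,\mu}w_{I,\mu}\approx w_{I,\mu}$. By \eqref{chords} the
nonnegative function $E_{I,\mu}|f_I|^2$ has spectrum in $C\mu R_I$. Hence, by
\eqref{locconst},
\begin{equation}\label{low}
E_{I,\mu}|f_I|^2\lc\big(E_{I,\mu}|f_I|^2\big)*w_{I,\mu}
\approx|f_I|^2*w_{I,\mu}.
\end{equation}

Choose $1=\mu_0\ge\mu_1\ge\dots\ge\mu_m=\ell/\kappa$ with
$\mu_{j+1}\ge\sigma\mu_j$ and $m\le C/\eta$. Set
$$g_{I,j}=\big(|f_I|^2*w_{I,\mu_j}\big)^{s/2},\qquad G_j=\sum_Ig_{I,j}.$$
Since $s\le2$, the function $g_{I,j}$ is $\mu_jR_I$-tempered of order $d+2$.
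Since $sr=p\ge2$, we have $\|g_{I,j}\|_r^r\le\|f_I\|_p^p$. Jensen's inequality,
\eqref{low} and \eqref{ww} give
$$E_{I,\mu_{j+1}}g_{I,j}\le
\Big(\big(E_{I,\mu_{j+1}}|f_I|^2\big)*w_{I,\mu_j}\Big)^{s/2}\lc g_{I,j+1}.$$
After a dilation by $\mu_j$, Lemma \ref{onescale} applies with
$\mu=\mu_{j+1}/\mu_j$. It shows that
$$\|G_j\|_r^r\lc\|G_{j+1}\|_r^r+\sigma^{-C}K^{r-r_0}\sum_I\|f_I\|_p^p .$$
We iterate this $m$ times. At the start $\sum_I|f_I|^s\lc G_0$, by
\eqref{locconst}.

At the end, \eqref{chords} shows that
$E_{I,\mu_m}(f_\theta\overline{f_{\theta'}})=0$ unless $\theta$ and $\theta'$
are within distance $C\ell$. For each $\theta$ there are at most $C$ such
$\theta'$. Thus $E_{I,\mu_m}|f_I|^2\lc E_{I,\mu_m}\sum_\theta|f_\theta|^2$, and
the second half of \eqref{low} gives
$$\|g_{I,m}\|_r^r\lc\Big\|\sum_\theta|f_\theta|^2\Big\|_{p/2}^{p/2}.$$
So $\|G_m\|_r^r$ is bounded by the last term in the proposition. Finally
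$\sigma^{-C}\le\delta^{-\eps}$ if $\eta$ is small enough.
\end{proof}

\section{Proof of Theorems \ref{curvethm} and \ref{conethm}}\label{mainproof}

We begin with $\cD(1)$. For $d=1$ the intervals $\gamma(\theta)$ do not
overlap, and their lengths lie between $\delta|\gamma(J_0)|$ and
$|\gamma(J_0)|$. Hence each point lies in at most $C\log\delta^{-1}$ of the
sets $\Omega_\theta$, and $\cD(1)$ follows from Plancherel's theorem.

Let $d\ge2$ and assume $\cD(d-1)$. For $\spec f_\theta\subset\Omega^*_\theta$
we shall prove \eqref{SQ} in case (S) and \eqref{DEC} in case (D). This implies
the same inequalities for curves. Indeed, if
$\spec f_\theta\subset\Omega_\theta$, and if $\phi$ is a Schwartz function on
$\R$ with spectrum in a sufficiently short interval $[1,1+h]$, then
$\phi(x_0)f_\theta(x)$ has spectrum in $\Omega_\theta^*$, with $2A$ in place of
$A$. In particular we shall have $\cD(d)$, which closes the induction.

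\subsection*{Reductions}
By Lemma \ref{reduction} we may assume that $\gamma$ has independent tangents.
Fix $0<\eta<1/4$. Let $\kappa$ be the power of $2$ with
$\delta^\eta/2<\kappa\le\delta^\eta$, and let $\nu=\delta^{\eta^2}$.

Use a smooth partition of unity in $\xi_0$, at scale $\kappa$, to split each
$f_\theta$ into $O(1/\kappa)$ pieces. Each piece is obtained by convolution
with a measure of bounded mass which does not depend on $\theta$. By
Minkowski's inequality this increases the right hand sides of \eqref{SQ} and
\eqref{DEC} by at most a constant factor. After a dilation, and at the cost of
a factor $C/\kappa$, we may thus assume that
\begin{equation}\label{trunc}
1\le\xi_0\le1+\kappa\qquad\text{on }\spec f_\theta .
\end{equation}
In case (D), since $\#\Theta\le C/\delta$, we may also assume that the norms
$\|f_\theta\|_p$ agree within a factor $2$. This costs a factor
$C\log\delta^{-1}$.

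For $\Theta'\subset\Theta$ let
$$\cN(\Theta')=\Big\|\Big(\sum_{\theta\in\Theta'}|f_\theta|^2\Big)^{1/2}\Big\|_p
\qquad\text{or}\qquad
\cN(\Theta')=\Big(\sum_{\theta\in\Theta'}\|f_\theta\|_p^2\Big)^{1/2}$$
in case (S) or case (D), respectively. The first expression is at most the
second. If $\Theta_1,\dots,\Theta_K$ are disjoint subsets of $\Theta'$, then
\begin{equation}\label{N1}
\sum_i\cN(\Theta_i)^p\le\cN(\Theta')^p .
\end{equation}
If moreover their cardinalities agree within a factor $2$, then
\begin{equation}\label{N2}
K^{r-r_0}\sum_i\cN(\Theta_i)^p\lc\cN(\Theta')^p .
\end{equation}
Indeed $r-r_0=0$ in case (S), and $r-r_0=p/2-1$ in case (D).

Let $\cB(v)$ be the best constant in
$$\Big\|\sum_{\theta\in\Theta'}f_\theta\Big\|_p^p\le\cB(v)\,\cN(\Theta')^p$$
for subfamilies $\Theta'$ contained in an interval $J$ with
$|P_J|\le v|P_{J_0}|$. Then $\cB(v)$ is finite, and $\cB(v)=0$ for $v<\delta$.

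\begin{lemma}\label{recursion}
For $0<v\le1$,
$$\cB(v)\lc\delta^{-\eta^3}\big(\cB(\nu v)+\nu^{-C}\cB(\kappa^{1/2}v)
+\kappa^{-C}\big).$$
\end{lemma}

\begin{proof}
Fix $J$ and $\Theta'$ as above. An affine map $z\mapsto Tz+z_0$ of $\R^d$
induces the linear map $(\xi_0,\xi')\mapsto(\xi_0,T\xi'+\xi_0z_0)$, which
respects the sets $\Omega_\theta^*$ and condition \eqref{trunc}. So we may
assume that $J$ is normalized and $0\in\gamma(J)$. By Lemma \ref{basic}(a),
\begin{equation}\label{fat}
c\delta B\subset P_\theta,\qquad\theta\in\Theta'.
\end{equation}

\subsubsection*{Choice of the parameter.}
Let $J_1,\dots,J_m$ be a $\nu$-subdivision of $J$. At most $C/\nu$ of the
$\theta$ are not contained in any $J_j$, and they contribute to the term
$\kappa^{-C}$. Those contained in one of $J_1,\dots,J_{d-1}$ contribute to the
term $\cB(\nu v)$. We discard both kinds, and may assume that $m\ge d$.

Apply Lemma \ref{transv} with $\cG=\{J_1,\dots,J_{d-1}\}$. After an orthogonal
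change of coordinates, $\gamma_1'\ge c\nu|\gamma'|$ on $J_d\cup\dots\cup J_m$.
On this interval we use $\gamma_1$ as the parameter. Then
$$\gamma'=(1,\Gamma),\qquad|\Gamma|\le C/\nu .$$

Call $(j_1,\dots,j_d)$ {\it separated} if $j_1\ge d$ and $j_{i+1}\ge j_i+2$ for
all $i<d$. For such a tuple and $t_i,t_i'\in J_{j_i}$ we have
\begin{equation}\label{sep}
\Big|\sum_{i=1}^d\big(\gamma(t_i)-\gamma(t_i')\big)\Big|
\ge c\nu\sum_{i=1}^d|t_i-t_i'| .
\end{equation}
To see this, choose signs $\epsilon_i$ with $\epsilon_i(t_i-t_i')\ge0$. Let
$\cG$ consist of those $J_{j_i+1}$ for which $\epsilon_i\ne\epsilon_{i+1}$,
together with enough of $J_1,\dots,J_{d-1}$ to make up $d-1$ intervals. Lemma
\ref{transv} gives a unit vector $x$ with $\epsilon_i\inn x{\gamma'}\ge c\nu$
on $J_{j_i}$ for all $i$. Now \eqref{sep} follows by integration.

\subsubsection*{Blocks.}
A {\it block} $I$ is the intersection of some $J_j$, $j\ge d$, with a dyadic
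interval of length $\kappa$. Since $P_I\subset P_J\cap\{|z_1|\le\kappa\}$,
\begin{equation}\label{smallblock}
|P_I|\le C\kappa|P_J|\le\kappa^{1/2}|P_J| .
\end{equation}
We discard the at most $C/\kappa$ intervals $\theta$ that are not contained in
a block. They again contribute to the term $\kappa^{-C}$. By \eqref{fat} the
remaining ones have length between $c\delta$ and $\kappa$. Sort them first by
their length, and then by the number of intervals of the same length class in
the same block, both within a factor $2$. This produces
$O(\log^2\delta^{-1})$ classes, and it suffices to treat one class, with
$\delta^{-\eta^3/2}$ in place of $\delta^{-\eta^3}$.

Denote this class again by $\Theta'$, and let $\Theta_I$ be its part in $I$.
We keep only the blocks with $\Theta_I\ne\emptyset$. Write $f$, $f_{J_j}$ and
$f_I$ for the sums of the $f_\theta$ over $\Theta'$, over its part in $J_j$,
and over $\Theta_I$.

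At a given point, consider the indices $j$ with $|f_{J_j}|\ge|f|/(2m)$. If
there are fewer than $2d$ of them, then $|f|\le4d\max_j|f_{J_j}|$. Otherwise
they contain a separated tuple. Thus
$$\|f\|_p^p\lc\sum_j\|f_{J_j}\|_p^p
+\nu^{-C}\max_{(j_1,\dots,j_d)}\int\prod_{i=1}^d|f_{J_{j_i}}|^{p/d},$$
with the maximum taken over separated tuples. By \eqref{N1} the first sum is at
most $\cB(\nu v)\cN(\Theta')^p$.

\subsubsection*{The transversal term.}
We claim that for a separated tuple
\begin{equation}\label{HY}
\int\prod_{i=1}^d|f_{J_{j_i}}|^{p/d}\lc
\nu^{-C}\max_j\Big\|\sum_{I\subset J_j}|f_I|^s\Big\|_r^r .
\end{equation}
Choose $t_I\in I$. By \eqref{trunc}, $f_I$ has spectrum within distance
$C\kappa/\nu$ of $(1,\gamma(t_I))$. So, for blocks $I_i\subset J_{j_i}$, the
product $f_{I_1}\cdots f_{I_d}$ has spectrum in a ball of radius $C\kappa/\nu$
centered at $(d,\sum_i\gamma(t_{I_i}))$. By \eqref{sep}, any fixed enlargements
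of these balls overlap $\lc\nu^{-2d}$ times. Both sides of \eqref{HY} scale
alike under dilations, so we may take the radii to be equal to $C$.

Let $\phi$ be a Schwartz function with spectrum in $B$ and $|\phi|\ge1$ on $B$,
and put $\phi_z=\phi(\cdot-z)$. Let $u=(r+d)/d$, with conjugate exponent
$u'=(r+d)/r$. By \eqref{exps},
$$u\ge2,\qquad p/d\le u,\qquad s\le u'.$$
Insert smooth Fourier projections to the balls, and interpolate between
Plancherel's theorem and the triangle inequality in $L^\infty$, as in
\cite{TVV}. This gives
\begin{align*}
\Big\|\prod_{i=1}^d\phi_zf_{J_{j_i}}\Big\|_u
&\lc\nu^{-C}\Big(\sum_{I_1,\dots,I_d}
\Big\|\prod_{i=1}^d\phi_zf_{I_i}\Big\|_u^{u'}\Big)^{1/u'}\\
&\lc\nu^{-C}\prod_{i=1}^d
\Big(\sum_{I\subset J_{j_i}}\|\phi_zf_I\|_s^s\Big)^{1/s}.
\end{align*}
In the second step we used H\"older's inequality, $s\le u'$, and Bernstein's
inequality $\|\phi_zf_I\|_{du}\lc\|\phi_zf_I\|_s$, which is valid also for
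$s<1$. Since $p/d\le u$, it follows that
$$\int_{z+B}\prod_{i=1}^d|f_{J_{j_i}}|^{p/d}\lc\nu^{-C}\prod_{i=1}^d
\Big(\int|\phi_z|^s\sum_{I\subset J_{j_i}}|f_I|^s\Big)^{r/d}.$$
Integrating in $z$, and using the inequalities of H\"older and Young, we obtain
\eqref{HY}.

It remains to verify Hypotheses \ref{hyp} on each $J_j$, $j\ge d$, with $\cI$
the collection of blocks in $J_j$. The curve $\Gamma$ is convex because
$\gamma$ has independent tangents. Let $\Pi$ be the orthogonal projection along
the tangent of $\gamma$ at the left endpoint of $J$, a point which is not in
$J_j$. If $x\ne0$ is orthogonal to this tangent, then $\inn x{\gamma'}$ has at
most $d-2$ zeros in $J_j$. So $\bar\gamma=\Pi\gamma$ is convex on $J_j$, by
Rolle's theorem. For a block $I$, \eqref{fat} and \eqref{TI} give
$c\delta B\subset P_I\subset T_I$. Hence $P_I^{\bar\gamma}=\Pi P_I$ contains a
ball of radius $c\delta$. So does $P_I^\Gamma$, by the second part of
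\eqref{TI} with $\zeta_1=0$. As $P^{\bar\gamma}_{J_j}$ and $P^\Gamma_{J_j}$
have diameter at most $C/\nu$, hypothesis (ii) holds. Hypothesis (iii) holds by
the choice of the class.

Now Proposition \ref{kakeya}, together with \eqref{smallblock}, \eqref{N2} and
$K\le C/\kappa$, yields
$$\Big\|\sum_{I\subset J_j}|f_I|^s\Big\|_r^r\lc
\big(\delta^{-\eta^3/2}\,\cB(\kappa^{1/2}v)+\kappa^{-C}\big)\cN(\Theta')^p .$$
Since $\nu\ge\kappa$, this proves the lemma.
\end{proof}

\begin{proof}[{\bf Proof of Theorems \ref{curvethm} and \ref{conethm}, concluded}]
We iterate Lemma \ref{recursion}, starting from $v=1$, until the argument of
$\cB$ is less than $\delta$. Since $\kappa^{1/2}\le\nu=\delta^{\eta^2}$, every
branch of the iteration has at most $\eta^{-2}+1$ steps. At most $2/\eta+1$ of
them pass through the term $\nu^{-C}\cB(\kappa^{1/2}v)$. Therefore
$$\cB(1)\lc\delta^{-\eta^3(\eta^{-2}+1)}\,\nu^{-C(2/\eta+1)}\,\kappa^{-C}
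\lc\delta^{-C'\eta},$$
where $C'$ does not depend on $\eta$. The initial reductions cost another
factor $\lc\delta^{-2\eta}$. As $\eta$ is arbitrary, \eqref{SQ} and \eqref{DEC}
follow for cones, and hence for curves. This completes the induction.
\end{proof}

\section{Polynomial curves and the proof of Theorem \ref{polthm}}\label{polsect}

In this section the constants may depend on the bound $k$ for the degree.

\begin{lemma}\label{volume}
Let $\gamma$ be as in Theorem \ref{polthm}. Then for every interval $J$,
$$|P_J|\approx\lambda(J)^{d(d+1)/2}.$$
\end{lemma}

\begin{proof}
Both sides are unchanged by affine reparametrizations and by translations of
$\R^d$. Under a linear map $T$ both are multiplied by $|\det T|$. We may thus
assume that $J=[0,1]$ and that $1,\gamma_1,\dots,\gamma_d$ are orthonormal in
$L^2(0,1)$. Such curves of degree at most $k$ form a compact set, on which both
sides are continuous. The left side is positive because $\gamma$ does not lie
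in a hyperplane. The right side is positive because the Wronskian of linearly
independent polynomials is not identically zero.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{polthm}}]
Let $J_0$ be the given interval. By Lemma \ref{volume},
$$|P_\theta|\ge cN^{-d(d+1)/2}|P_{J_0}|,\qquad\theta\in\Theta .$$
The Wronskians $W(\gamma_1',\dots,\gamma_j')$, $1\le j\le d$, are nonzero
polynomials, with at most $d^2k$ zeros in all. By (F2), $\gamma$ has
independent tangents, and so is convex, on every interval which avoids these
zeros. At most $2d^2k$ members of $\Theta$ contain a zero, and we handle them
by the triangle inequality. The others form at most $d^2k+1$ families, each of
which is a $cN^{-d(d+1)/2}$-family for a convex arc of $\gamma$. It remains to
apply Theorems \ref{curvethm} and \ref{conethm} to these families.
\end{proof}

\end{document}
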